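# Bounded measurable conductivities in the fractional Calderón and Gel'fand problems: uniqueness in the plane, counterexamples in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct a continuum of bounded, uniformly elliptic matrix conductivities $A$, no two related by a change of variables, that have identical data. They have the same exterior Dirichlet-to-Neumann map for $(-\operatorname{div}A\nabla)^s$ for every $s\in(0,1)$, the same Cauchy data at every frequency, and the same boundary spectral data. Thus uniqueness fails for bounded measurable coefficients both in the anisotropic fractional Calderón problem and in Gel'fand's problem. In the plane, by contrast, the exterior data of $(-\operatorname{div}A\nabla)^s+q$ determine bounded measurable $A$ and $q$ up to the natural gauge. In all dimensions $n\geq 2$ they determine a scalar Lipschitz conductivity together with a bounded potential. This solves the nonlocal diffuse optical tomography problem of Lin and Zimmermann.

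## 1. Introduction

### 1.1. Setting

Let $n\ge2$ and $0<s<1$. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain with connected exterior $\Omega_e=\mathbb R^n\setminus\overline\Omega$.

A *conductivity* is a measurable real symmetric matrix field $A$ on $\mathbb R^n$ with $c^{-1}I\le A\le cI$ for some $c$. Let $\mathcal A(\Omega)$ be the set of conductivities equal to $I$ on $\Omega_e$. The form
$$\mathcal E_A(u,v)=\int A\nabla u\cdot\nabla\bar v,\qquad u,v\in H^1(\mathbb R^n),$$
defines the self-adjoint operator $L_A=-\operatorname{div}A\nabla$ on $L^2(\mathbb R^n)$. By interpolation, $L_A^{s/2}$ has domain $H^s(\mathbb R^n)$, with equivalent norms.

For real $q\in L^\infty(\Omega)$ put
$$\mathcal B_{A,q}(u,v)=(L_A^{s/2}u,L_A^{s/2}v)+\int_\Omega qu\bar v .$$
Let $\widetilde H^s(\Omega)$ be the closure of $C_c^\infty(\Omega)$ in $H^s(\mathbb R^n)$. We call $(A,q)$ *admissible* if $A\in\mathcal A(\Omega)$ and $\mathcal B_{A,q}$ has trivial kernel on $\widetilde H^s(\Omega)$. The kernel condition holds whenever $q\ge0$.

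For admissible $(A,q)$ and $f\in C_c^\infty(\Omega_e)$, the Fredholm alternative gives a unique $u^f\in f+\widetilde H^s(\Omega)$ with
$$(L_A^s+q)u^f=0\quad\text{in }\Omega,$$
and $\|u^f\|_{H^s}\le C\|f\|_{H^s}$. The exterior Dirichlet-to-Neumann (DN) map is $\Lambda^s_{A,q}f=L_A^su^f|_{\Omega_e}$. It is symmetric, since
$$(\Lambda^s_{A,q}f,g)=\mathcal B_{A,q}(u^f,g)=\mathcal B_{A,q}(u^f,u^g).$$

For $\lambda\in\mathbb C$, the local Cauchy data are
$$\mathcal C_A(\lambda)=\{(u,\ A\nabla u\cdot\nu)|_{\partial\Omega}:\ u\in H^1(\Omega),\ -\operatorname{div}A\nabla u=\lambda u\}.$$
Calderón's problem asks for $A$ given $\mathcal C_A(0)$. Gel'fand's problem asks for $A$ given $\mathcal C_A(\lambda)$ for all $\lambda$, or given the eigenvalues and the boundary data of normalized eigenfunctions.

For a bi-Lipschitz homeomorphism $\Phi$ of $\mathbb R^n$ set
$$\Phi_*A=\frac{D\Phi\,A\,D\Phi^T}{|\det D\Phi|}\circ\Phi^{-1}.$$
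Suppose $\Phi$ is the identity on $\Omega_e$. If it also preserves volume, then $(A,q)$ and $(\Phi_*A,q\circ\Phi^{-1})$ have the same data, and we call them *gauge equivalent*. For $n\ge3$, the number
$$\mathcal V(A)=\int_\Omega(\det A)^{1/(n-2)}\,dx$$
satisfies $\mathcal V(\Phi_*A)=\mathcal V(A)$ whether or not $\Phi$ preserves volume.

### 1.2. Previous results

**The fractional problem.** Ghosh, Salo and Uhlmann [GSU] recovered $q$ when $A=I$, and Ghosh, Lin and Xiao [GLX] did so for a known smooth $A$. For $q=0$ and regular $A$, the problem was reduced to Calderón's in [GU, CGRU]. Smooth Riemannian metrics without potential were recovered in [FGKU, FGKRSU].

Lin and Zimmermann [LZ] asked whether a smooth scalar conductivity $\sigma$ and a potential $q$ can be recovered together. They proved this when the conductivities agree near $\partial\Omega$ and one potential vanishes. Feizmohammadi, Krupchyk and Uhlmann [FKU] recently recovered a smooth metric and a smooth potential on any closed manifold, and they announce a paper on the corresponding Euclidean exterior problem.

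For a different model, with kernel $\gamma^{1/2}(x)\gamma^{1/2}(y)|x-y|^{-n-2s}$, Uhlmann and Zimmermann [UZ] proved uniqueness for $\gamma\in L^\infty$ in every dimension.

**The local problems.** Gel'fand's problem for smooth coefficients was solved by the boundary control method [BK, KKL]; see [HL] for an extension under Ricci curvature bounds. Calderón's problem is solved for all bounded measurable conductivities in the plane [ALP], and for scalar Lipschitz conductivities when $n\ge3$ [CR].

The closest counterexamples use degenerate coefficients [GKLU], partial data at zero frequency [DKN], or one nonzero frequency [DEHKN]. A recent preprint of OpenAI [O] gives two bounded measurable scalar conductivities in $\mathbb R^3$ with the same data at $\lambda=0$. To my knowledge, no uniformly elliptic counterexample was known for full data at all frequencies, or for $\Lambda^s_{A,0}$.

### 1.3. New results

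**Theorem A (nonuniqueness).** *Let $n\ge3$. There are a compact set $E\subset\Omega$ and conductivities $A_t$, $t\in[0,1]$, with common ellipticity constants and equal to $I$ off $E$, such that $t\mapsto\mathcal V(A_t)$ is injective and the following are independent of $t$:*

1. *the map $\Lambda^s_{A_t,0}$, for every $s\in(0,1)$;*
2. *the set $\mathcal C_{A_t}(\lambda)$, for every $\lambda\in\mathbb C$;*
3. *the Dirichlet and Neumann eigenvalues in $\Omega$, and the restrictions to $\Omega\setminus E$ of suitable orthonormal eigenbases;*
4. *the compression of $\beta(L_{A_t})$ to $L^2(\mathbb R^n\setminus E)$, for every bounded Borel function $\beta$. This includes the heat and wave propagators.*

For the next two theorems, let $(A_1,q_1)$ and $(A_2,q_2)$ be admissible, let $W_1,W_2\subset\Omega_e$ be any nonempty open sets, and assume
$$\Lambda^s_{A_1,q_1}f|_{W_2}=\Lambda^s_{A_2,q_2}f|_{W_2}\qquad\text{for all }f\in C_c^\infty(W_1).\tag{1}$$

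**Theorem B (removal of the unknown potential).** *If (1) holds, then $\mathcal C_{A_1}(\lambda)=\mathcal C_{A_2}(\lambda)$ for all $\lambda\in\mathbb C$.*

No regularity or unique continuation property of $A_j$ is assumed here.

**Theorem C (simultaneous uniqueness).** *Assume (1).*

- *(a) If $n=2$, then $(A_1,q_1)$ and $(A_2,q_2)$ are gauge equivalent. If both conductivities are scalar, the pairs are equal.*
- *(b) If $n\ge3$ and $A_j=\sigma_jI$ with $\sigma_j|_\Omega$ Lipschitz, then $\sigma_1=\sigma_2$ and $q_1=q_2$.*

Theorem C answers the question of [LZ]. Theorems A and C(a) show that, for $n\ge2$, uniqueness up to gauge in the class $\mathcal A(\Omega)$ holds exactly when $n=2$. Our counterexamples are anisotropic. The case of scalar $\sigma\in L^\infty$ with $n\ge3$ is not decided here.

**Idea of the construction.** We build a conductivity in $\mathbb R^3$ with a hidden symmetry. This is a unitary involution $T$ that commutes with the operator, changes nothing outside a compact set, and exchanges parts of a Cantor set $K$. We take a function $h$ that is harmonic off $K$ and satisfies $Th=-h$, and we multiply the conductivity and the volume density by $(1\pm\varepsilon h)^2$. Then $T$ intertwines the two resulting operators, at all frequencies at once.

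Multiplying by the square of a function that is harmonic off a Cantor set is an idea from [O], with a precursor in [DKN]. The cancellation used in [O] is specific to $\lambda=0$. The rotating squares below are borrowed from Depauw's mixing flow [D].

## 2. Twins

Let $A_1,A_2$ be conductivities equal to $I$ off a compact set $E$. We call them *twins on $E$* if there is a unitary operator $U$ on $L^2(\mathbb R^n)$ such that
$$UH^1=H^1,\qquad \mathcal E_{A_2}(Uu,Uv)=\mathcal E_{A_1}(u,v),\qquad Uu=u\ \text{ off }E\ \text{ for all }u.$$

Since $U$ is isometric, it fixes every function that vanishes on $E$. So it is the direct sum of a unitary operator on $L^2(E)$ and the identity. In particular it acts on $L^2(G)$ for every open $G\supset E$.

Take $\chi\in C_c^\infty(G)$ equal to $1$ near $E$. The formula $Uu=U(\chi u)+(1-\chi)u$ shows that $U$ is a bijection of $H^1(G)$. The energy densities of $u$ and $Uu$ agree off $E$. Their integrals over $E$ agree too, because they are those of $\chi u$ and $U(\chi u)$. Hence
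$$\int_GA_2\nabla Uu\cdot\nabla\overline{Uv}=\int_GA_1\nabla u\cdot\nabla\bar v,\qquad u,v\in H^1(G).\tag{2}$$

**Lemma 1.** *Twins on $E\subset\Omega$ have the same data 1–4 of Theorem A.*

*Proof.* On $\Omega$, the operator $U$ is unitary, preserves boundary traces and satisfies (2). This gives 2 and 3. On $\mathbb R^n$ we have $UL_{A_1}=L_{A_2}U$, which gives 4.

The intertwining also shows that $U$ is a bijection of $H^s$ carrying $\mathcal B_{A_1,0}$ to $\mathcal B_{A_2,0}$. For $u\in H^s$, the functions $U^{\pm1}u-u$ are supported in $E$, so they lie in $\widetilde H^s(\Omega)$. Thus $U$ preserves $\widetilde H^s(\Omega)$, and it fixes each element of $C_c^\infty(\Omega_e)$. Therefore $Uu_1^f=u_2^f$, and $\mathcal B_{A_2,0}(u_2^f,g)=\mathcal B_{A_1,0}(u_1^f,g)$ for $f,g\in C_c^\infty(\Omega_e)$. ∎

## 3. A conductivity with a hidden symmetry

In Sections 3 and 4 functions are real, and operators are complexified at the end.

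### 3.1. A mixing cube

Let $Q=[0,1]^2$. For $0\le t\le1$, let $R_t:Q\to Q$ move each point clockwise along the concentric square through it, by the fraction $t/4$ of that square's perimeter.

Explicitly, write points relative to the centre as $r\,c(\tau)$, where $c$ parametrizes $\partial[-1,1]^2$ clockwise by arclength. Then $R_t$ is the map $\tau\mapsto\tau+2t$, and the area element is $r\,dr\,d\tau$. So $R_t$ preserves area, the maps $(t,y)\mapsto R_t^{\pm1}y$ are Lipschitz, and
$$R_0=\mathrm{id},\qquad R_1(y_1,y_2)=(y_2,1-y_1).$$

Let $\ell(x)=\operatorname{dist}(x,2\mathbb Z)$ and $I_j=[2^{-j-1},2^{-j}]$ for $j\ge0$. Put $(y',y'')=(y_1,y_2)$ for even $j$ and $(y',y'')=(y_2,y_1)$ for odd $j$. For $(z,y)$ in the layer $I_j\times Q$ define
$$(\theta,\phi)=R_{2-2^{j+1}z}\big(\ell(2^jy'),\ \ell(2^{j+1}y'')\big).$$

At $z=2^{-j}$ we have $\theta=\ell(2^jy')$, and at $z=2^{-j-1}$ we have $\theta=\ell(2^{j+1}y'')$. Hence **$\theta$ is continuous on $(0,1]\times Q$, and $\theta=y_1$ at $z=1$**. We do not need $\phi$ to be continuous between layers.

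The map $(\ell(2^jy'),\ell(2^{j+1}y''))$ sends each of $N=2^{2j+1}$ congruent rectangles affinely onto $Q$. The products of these rectangles with $I_j$ are the *cells of level $j$*. Each cell has the following properties:

- $(z,\theta,\phi)$ maps it bijectively onto $I_j\times Q$.
- Its volume element is $N^{-1}dz\,d\theta\,d\phi$.
- The coordinates $(z,2^{-j}\theta,2^{-j}\phi)$ are bi-Lipschitz on it. By scaling, the constant is independent of $j$.

### 3.2. A comb

Let $Z\subset\mathbb R^2$ be the union of the rectangle $Z_*=[-4,4]\times[0,1]$ and five unit squares, the *teeth*
$$Z_0=[-\tfrac12,\tfrac12]\times[1,2],\qquad Z_i=[2i-\tfrac{11}2,\,2i-\tfrac92]\times[-1,0]\quad(1\le i\le4).$$
The *tip* of a tooth is its side farthest from $Z_*$. On a tooth we use the coordinates $z$, the distance to the tip, and $y_1$, the distance to the left side. The reflection $r$ in the vertical axis maps tip $0$ to itself, and tip $i$ to tip $5-i$ for $1\le i\le4$.

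Let $P=Z\times[0,1]$, with last coordinate $y_2$. Its *ports* are the squares $\Pi_i=(\text{tip }i)\times[0,1]$. Each $Z_i\times[0,1]$ is a copy of the mixing cube. We regard $Z_*\times[0,1]$ as one more cell, with $j=0$, $N=1$ and Cartesian coordinates $(z,\theta,\phi)$, where $\phi=y_2$.

Define $\pi:P\setminus\bigcup_i\Pi_i\to Z$ as follows. Over $Z_*$ it is the projection. Over a tooth it sends $(z,y)$ to the point of that tooth with coordinates $(z,\theta(z,y))$. By §3.1, $\pi$ is continuous.

Away from the tips, $Z$ is divided into rectangles $Y$, namely $Z_*$ and the strips $\{z\in I_j\}$ in the teeth. Each $Y$ has a level $j$ and has $N$ cells over it. On a cell of level $j$ put
$$e(u,v)=u_zv_z+4^j(u_\theta v_\theta+u_\phi v_\phi),$$
with derivatives taken in the coordinates $(z,\theta,\phi)$. Then $C^{-1}|\nabla u|^2\le e(u,u)\le C|\nabla u|^2$ almost everywhere on $P$.

Let $\mathcal F$ be the space of continuous functions $F$ on $Z$ that are constant on each tip, Lipschitz on each $Y$, and satisfy
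$$[F]:=\sup_Y\ \operatorname*{ess\,sup}_Y\,\big(|F_z|+2^j|F_\theta|\big)<\infty .$$
Put
$$\mathcal E_Z(F,G)=\sum_Y\int_Y(F_zG_z+4^jF_\theta G_\theta).$$
Composition with $r$ preserves $\mathcal F$, $[\,\cdot\,]$, $\mathcal E_Z$ and the inner product of $L^2(Z)$.

For $u\in\operatorname{Lip}(P)$ define, on each $Y$,
$$Mu(z,\theta)=\frac1N\sum_{\text{cells over }Y}\ \int_0^1u(z,\theta,\phi)\,d\phi .$$

**Lemma 2.** *Let $F\in\mathcal F$ and $u\in\operatorname{Lip}(P)$.*

- *(a) $F\circ\pi$ extends to a Lipschitz function on $P$ with constant at most $C[F]$. On $\Pi_i$ it equals the value of $F$ on tip $i$. Also $M(F\circ\pi)=F$.*
- *(b) $Mu$ extends to an element of $\mathcal F$ with $[Mu]\le C\operatorname{Lip}(u)$. Its value on tip $i$ is the mean of $u$ over $\Pi_i$.*
- *(c) $\int_P(F\circ\pi)\,u=\int_ZF\,Mu$ and $\int_Pe(F\circ\pi,u)=\mathcal E_Z(F,Mu)$.*

*Proof.* (a) Off the ports, the cells are locally finite, $F\circ\pi$ is continuous, and its gradient is bounded by $C[F]$. Any two points off the ports can be joined in $P$, avoiding the ports, by a polygonal path of length comparable to their distance. This gives the Lipschitz bound. The other statements follow from the definitions.

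(b) On $Y$, averaging commutes with $\partial_z$ and $\partial_\theta$. Hence
$$|(Mu)_z|+2^j|(Mu)_\theta|\le C\operatorname{Lip}(u).$$
In a tooth, for every fixed $z\in I_j$ and every continuous $g$,
$$\int_Qu(z,y)\,g(\theta(z,y))\,dy=\int_0^1Mu(z,\theta)\,g(\theta)\,d\theta.\tag{3}$$
At an interface between layers, the left side is the same for both layers, because $\theta$ is continuous. So the two definitions of $Mu$ agree there. At $z=1$ we have $\theta=y_1$, and (3) shows that $Mu$ agrees with its definition on $Z_*$.

Finally, take $g=1$ in (3). Since $|(Mu)_\theta|\le C2^{-j}\operatorname{Lip}(u)$, we get $Mu(z,\cdot)\to\int_Qu(0,y)\,dy$ uniformly as $z\to0$.

(c) On a cell, $e(F\circ\pi,u)=F_zu_z+4^jF_\theta u_\theta$. Integrate this, and likewise $Fu$, against $N^{-1}dz\,d\theta\,d\phi$, and sum over the cells. ∎

### 3.3. Placing the comb in space

Consider the octahedron
$$O=\{x\in\mathbb R^3:\ \max(|x_1|,|x_2|)+|x_3|\le1\},$$
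and put $O^+=O\cap\{x_3\ge0\}$ and $\Sigma=\partial O\cap\{x_3\ge0\}$. Let $\kappa=4/9$ and $S_i(x)=\kappa x+c_i$, where $c_1,\dots,c_4$ are the points $(\pm\frac12,\pm\frac12,0)$.

Since $\kappa<\frac12$, the sets $S_iO$ are disjoint and lie in the interior of $O$. Let $D$ be the closure of $O^+\setminus\bigcup_iS_iO^+$. It is a pyramid with four pyramidal dents in its base.

**Lemma 3.** *There are a piecewise linear (PL) homeomorphism $X:P\to D$ and isometries $\iota_i:\Pi_0\to\Pi_i$ such that $|\det DX|$ is a constant $J$, $X(\Pi_0)=\Sigma$, and $X\circ\iota_i=S_i\circ X$ on $\Pi_0$ for $1\le i\le4$.*

*Proof.* Both $P$ and $D$ are PL $3$-balls. The ports are five disjoint PL discs in $\partial P$, and $\Sigma,S_1\Sigma,\dots,S_4\Sigma$ are five disjoint PL discs in $\partial D$.

Choose a PL homeomorphism $g:\Pi_0\to\Sigma$ preserving the boundary orientations. Choose the isometries $\iota_i$ so that each $S_ig\iota_i^{-1}$ also preserves them. By the PL disc theorem [RS, Ch. 3], these five maps extend to a PL homeomorphism $\partial P\to\partial D$. By coning, it extends to a PL homeomorphism $X_0:P\to D$.

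It remains to correct the Jacobian. Triangulate $P$ so that $X_0$ is affine on each tetrahedron, and consider measures with positive constant density on each tetrahedron. We claim that any two such measures with equal total mass are related by a PL homeomorphism fixing $\partial P$.

Identify two tetrahedra sharing a face simplicially with a regular bipyramid. Move the centre of the common face along the axis, and extend conically, keeping the boundary of the bipyramid fixed. This gives PL maps $G_t$, $|t|<1$, with Jacobians $1+t$ and $1-t$ on the two halves. The maps $G_{t'}^{-1}G_t$ redistribute mass between the two tetrahedra in any positive proportion, keeping the density constant on each.

All tetrahedra are connected through faces. So finitely many such transfers, each small enough to keep the masses positive, prove the claim.

Now let $J=|D|/|P|$, let $G$ push $J\,dx$ to $|\det DX_0|\,dx$, and set $X=X_0\circ G$. ∎

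For a finite word $\alpha$ in the letters $1,\dots,4$, put $S_\alpha=S_{\alpha_1}\circ\dots\circ S_{\alpha_k}$ and $X_\alpha=S_\alpha\circ X$. Let
$$K=\bigcap_k\ \bigcup_{|\alpha|=k}S_\alpha O\ \subset\ \{x_3=0\}.$$
The points $x_\omega$ of this Cantor set are indexed by infinite words $\omega$.

The blocks $X_\alpha(P)$ tile $O^+\setminus K$ and are locally finite there. Distinct blocks meet only along the surfaces $X_\alpha(\Pi_i)=X_{\alpha i}(\Pi_0)$, and $X_\alpha\circ\iota_i=X_{\alpha i}$ on $\Pi_0$.

Define a symmetric matrix field $\mathsf a$ on $O^+$ by
$$(\mathsf a\nabla u\cdot\nabla v)\circ X_\alpha=\kappa^{-2|\alpha|}\,e(u\circ X_\alpha,\,v\circ X_\alpha).$$
Extend it to $O$ by pushing forward under the reflection $x_3\mapsto-x_3$, and set $\mathsf a=I$ off $O$. Since $X$ is bi-Lipschitz, $\mathsf a$ is bounded and uniformly elliptic.

The three terms of $e$ give
$$\mathsf a=V_1\otimes V_1+V_2\otimes V_2+V\otimes V\quad\text{on }O,$$
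with bounded measurable vector fields. Here $V$ corresponds to $2^j\partial_\phi$.

### 3.4. The involution

Define $\gamma:K\to K$ by $\gamma(x_{i\omega})=x_{(5-i)\omega}$.

**Proposition 4.** *There is a linear involution $T$ of $\operatorname{Lip}_c(\mathbb R^3)$ such that:*

- *(i) $T$ preserves the $L^2$ inner product and $\mathcal E_{\mathsf a}$;*
- *(ii) $Tu=u$ off $O$, and $Tu=u$ everywhere if $u$ is constant on $O$;*
- *(iii) $Tu=u\circ\gamma$ on $K$, and $\|Tu\|_\infty\le3\|u\|_\infty$;*
- *(iv) $V\cdot\nabla Tu=V\cdot\nabla u$ almost everywhere in $O$.*

*Proof.* Call a family $F=(F_\alpha)$ in $\mathcal F$ *coherent* if $[F_\alpha]\le C\kappa^{|\alpha|}$ for some $C$, and the value of $F_\alpha$ on tip $i$ equals that of $F_{\alpha i}$ on tip $0$, for all $\alpha$ and $1\le i\le4$.

Define its lift by $\widehat F\circ X_\alpha=F_\alpha\circ\pi$. By Lemma 2(a), $\widehat F$ is locally Lipschitz with bounded gradient on the convex set $O\cap\{x_3>0\}$. It therefore extends to a Lipschitz function on $O$ that is even in $x_3$. It satisfies $V\cdot\nabla\widehat F=0$.

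For $u\in\operatorname{Lip}(O)$, let $u^{\rm ev}$ be its even part in $x_3$, and put $(\mathbf Mu)_\alpha=M(u^{\rm ev}\circ X_\alpha)$. This family is coherent by Lemma 2(b), because the maps $\iota_i$ preserve area. Also $\mathbf M\widehat F=F$. Lemma 2(c) gives
$$\begin{aligned}\int_O\widehat F\,u&=2J\sum_\alpha\kappa^{3|\alpha|}\int_ZF_\alpha\,(\mathbf Mu)_\alpha,\\ \int_O\mathsf a\nabla\widehat F\cdot\nabla u&=2J\sum_\alpha\kappa^{|\alpha|}\,\mathcal E_Z\big(F_\alpha,(\mathbf Mu)_\alpha\big).\end{aligned}\tag{4}$$

Define an involution of coherent families by
$$F^*_\emptyset=F_\emptyset\circ r,\qquad F^*_{i\alpha}=F_{(5-i)\alpha}.$$
By (4), $\widehat F$ and $\widehat{F^*}$ have the same $L^2$ norm and the same energy on $O$. They also agree on $\partial O$, where both equal the constant value of $F_\emptyset$ on tip $0$.

For $u\in\operatorname{Lip}_c(\mathbb R^3)$, put $F=\mathbf Mu$ and define
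$$Tu=(u-\widehat F)+\widehat{F^*}\ \text{ on }O,\qquad Tu=u\ \text{ off }O.$$
Then $Tu$ is Lipschitz and $\mathbf MTu=F^*$, so $T^2=\mathrm{id}$. Since $\mathbf M(u-\widehat F)=0$, formula (4) shows that $u-\widehat F$ is orthogonal to every lift, both in $L^2(O)$ and in energy. This proves (i). Properties (ii), (iv) and the supremum bound follow from the definition of $T$.

The values of $F_\alpha$ are averages of values of $u$ on $S_\alpha O$. Letting $\alpha$ run through the initial segments of an infinite word, we find $\widehat F=u$ and $\widehat{F^*}=u\circ\gamma$ on $K$. This proves (iii). ∎

By density, $T$ extends to an isometric involution of $L^2$, and of $H^1$ with the norm given by $\mathcal E_{\mathsf a}$ and $L^2$. Properties (ii) and (iv) persist. By mollification and the supremum bound, (iii) holds for all $u\in H^1\cap C_c$.

## 4. Proof of Theorem A

Let $B=B(0,3)\subset\mathbb R^3$, so that $O\subset B$.

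### Step 1. An odd potential

Let $\mu_0$ be the probability measure on $K$ with $\mu_0(S_\alpha K)=4^{-|\alpha|}$. Put
$$\mu=(S_1)_*\mu_0-(S_4)_*\mu_0 .$$
Then $\mu\ne0$ and $\gamma_*\mu=-\mu$.

For Lipschitz $\varphi$, let $m_k$ be the average over $|\alpha|=k$ of the means of $\varphi$ on $S_\alpha O$. Then $m_k\to\int\varphi\,d\mu_0$. The Poincaré and Hölder inequalities give
$$|m_{k+1}-m_k|\le C(4\kappa^2)^{-k}\sum_{|\alpha|=k}\int_{S_\alpha O}|\nabla\varphi|\le C(4\kappa^2)^{-k}(4\kappa^3)^{k/4}\|\nabla\varphi\|_{L^{4/3}(O)}.$$
The factor on the right is $(64\kappa^5)^{-k/4}$. It is summable because $64\kappa^5=65536/59049>1$.

Apply this to $\varphi\circ S_1$ and $\varphi\circ S_4$, and compare their means by the Poincaré inequality. We obtain
$$\Big|\int\varphi\,d\mu\Big|\le C\|\nabla\varphi\|_{L^{4/3}(O)}.$$
By the Hahn–Banach theorem, $\mu=\operatorname{div}g$ for some $g\in L^4$ supported in $O$.

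Let $h\in H^1_0(B)$ solve $-\operatorname{div}\mathsf a\nabla h=\mu$. Since $g\in L^4$ and $4>3$, the De Giorgi–Nash theorem [GT, Theorem 8.24] shows that $h$ is locally Hölder continuous in $B$.

The involution $T$ preserves $H_0^1(B)$. For $\varphi\in\operatorname{Lip}_c(B)$,
$$\mathcal E_{\mathsf a}(Th,\varphi)=\mathcal E_{\mathsf a}(h,T\varphi)=\int\varphi\circ\gamma\,d\mu=-\int\varphi\,d\mu .$$
Hence $Th=-h$. Proposition 4 now gives
$$h=0\ \text{ off }O,\qquad h\circ\gamma=-h\ \text{ on }K,\qquad V\cdot\nabla h=0,\qquad\int h=0 .\tag{5}$$
For the last identity, pair $h$ with a cutoff equal to $1$ on $O$, which is fixed by $T$. Since $h\ne0$ and $\int h=0$, there is a ball $B'\subset O$ on which $h>0$.

For a constant $m\ge0$, to be chosen later, put
$$\mathsf a'=\mathsf a+m\,1_{B'}\,V\otimes V .$$
On $B'$ we have $\det\mathsf a'=(1+m)\det\mathsf a$. By (i) and (iv), $T$ preserves $\mathcal E_{\mathsf a'}$. By (5), $\mathsf a'\nabla h=\mathsf a\nabla h$. A cutoff and mollification therefore give
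$$\mathcal E_{\mathsf a'}(h,\varphi)=\int\varphi\,d\mu\qquad\text{for all }\varphi\in H^1\cap C_c(\mathbb R^3).\tag{6}$$

### Step 2. Two ground state transforms

Fix $\eta\in C_c^\infty(B\setminus O)$ with $\int\eta=1$. Choose $\varepsilon>0$ so small that
$$w_\pm=1\pm\varepsilon h\qquad\text{and}\qquad\rho=1-\varepsilon^2\|h\|_{L^2}^2\,\eta$$
are all at least $\frac12$. By (5), $\int_B\rho w_\pm^2=|B|$.

For $u\in\operatorname{Lip}_c$ and $w=w_\pm$ we have the pointwise identity
$$w^2\,\mathsf a'\nabla\frac uw\cdot\nabla\frac uw=\mathsf a'\nabla u\cdot\nabla u-\mathsf a'\nabla w\cdot\nabla\frac{u^2}w .\tag{7}$$
Integrating and using (6),
$$\mathcal E_{w_\pm^2\mathsf a'}\Big(\frac u{w_\pm},\frac u{w_\pm}\Big)=\mathcal E_{\mathsf a'}(u,u)\mp\varepsilon\int\frac{u^2}{w_\pm}\,d\mu .$$
On $K$ we have $(Tu)^2/w_-=(u^2/w_+)\circ\gamma$. Since $\gamma_*\mu=-\mu$, it follows that
$$\mathcal E_{w_-^2\mathsf a'}\Big(\frac{Tu}{w_-},\frac{Tu}{w_-}\Big)=\mathcal E_{w_+^2\mathsf a'}\Big(\frac u{w_+},\frac u{w_+}\Big).\tag{8}$$

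The spaces $w_\pm^{-1}\operatorname{Lip}_c$ are dense in $H^1$. Indeed, if $\varphi\in C_c^\infty$, the mollifications $u_k$ of $w\varphi$ converge uniformly and in $H^1$. As $\nabla w\in L^2$, this gives $u_k/w\to\varphi$ in $H^1$.

Define $U_0v=w_-^{-1}T(w_+v)$. Because $\rho=1$ on $O$, the operator $U_0$ is unitary from $L^2(\rho w_+^2dx)$ to $L^2(\rho w_-^2dx)$. It changes nothing off $O$. By (8) and density, it maps $H^1$ onto $H^1$ and carries $\mathcal E_{w_+^2\mathsf a'}$ to $\mathcal E_{w_-^2\mathsf a'}$.

### Step 3. Removing the densities

We use the Dacorogna–Moser theorem [DM, Theorem 1]. It states that a positive $f\in C^{0,\delta}(\overline B)$, $0<\delta<1$, with $\int_Bf=|B|$ is the Jacobian of a $C^{1,\delta}$ diffeomorphism of $\overline B$ fixing $\partial B$ pointwise.

Let $\Phi_\pm$ be such maps for $f=\rho w_\pm^2$, extended by the identity. Put
$$A_\pm=(\Phi_\pm)_*(w_\pm^2\mathsf a'),\qquad Uv=\big(U_0(v\circ\Phi_+)\big)\circ\Phi_-^{-1}.$$
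By Step 2 and a change of variables, $A_+$ and $A_-$ are twins on $\overline B$.

Let $p=1/(n-2)$. Since $(\det A_\pm)\circ\Phi_\pm=\rho^{-1}w_\pm^4\det\mathsf a'$, we have
$$\int_B(\det A_+)^p-\int_B(\det A_-)^p=\int_O\big(w_+^{2+4p}-w_-^{2+4p}\big)(\det\mathsf a')^p .\tag{9}$$
The part of the last integral outside $B'$ does not depend on $m$. The part over $B'$ is a positive constant times $(1+m)^p$. We fix $m$ so that (9) is nonzero.

For $n=3$, this gives twins with different values of $\mathcal V$.

### Step 4. Higher dimensions

Let $n\ge4$ and $G=B(0,4)\subset\mathbb R^3$. The map
$$\Psi(x,\omega)=\big(x_1,\ x_2,\ (x_3+5)^{1/(n-2)}\omega\big)$$
embeds $G\times S^{n-3}$ as an open subset of $\mathbb R^n$. Its Jacobian is the constant $1/(n-2)$.

On $E'=\Psi(\overline B\times S^{n-3})$ define $\widetilde A_\pm$ by
$$(\widetilde A_\pm\nabla u\cdot\nabla u)\circ\Psi=A_\pm\nabla_xv\cdot\nabla_xv+|\nabla_\omega v|^2,\qquad v=u\circ\Psi,$$
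and put $\widetilde A_\pm=I$ elsewhere. Let $\widetilde U$ act as $U$ in the variable $x$ on the image of $\Psi$, and as the identity elsewhere.

The operator $\widetilde U$ is unitary and changes nothing off $E'$. By (2), it carries the $x$-energy for $A_+$ to that for $A_-$. It commutes with $\nabla_\omega$, so it also preserves the $\omega$-energy on $E'$. Thus $\widetilde U$ and its inverse preserve $H^1$, and $\widetilde A_\pm$ are twins on $E'$.

On $\overline B\times S^{n-3}$ we have $(\det\widetilde A_\pm)\circ\Psi=(n-2)^{-2}\det A_\pm$. So (9) shows that the values of $\mathcal V$ differ.

### Step 5. A continuum

Translating and dilating a pair of twins gives twins with the same ellipticity constants. Choose disjoint open balls $B_k$, $k\ge1$, inside a compact set $E\subset\Omega$, with $|B_k|=c\,2^{-k}$.

For $t\in[0,1]$ choose a binary expansion $t=\sum t_k2^{-k}$. Put a similar copy of the first twin compactly inside $B_k$ if $t_k=0$, and of the second twin if $t_k=1$. Let $A_t=I$ elsewhere.

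Let $U_t$ be the direct sum of the corresponding operators $U^{(k)}$ over the indices with $t_k=1$, extended by the identity. For $u\in H^1$, formula (2) shows that $U^{(k)}u-u\in H_0^1(B_k)$, with norm at most $C\|u\|_{H^1(B_k)}$. The constant depends only on the ellipticity. Hence $U_t$, and likewise its inverse, preserves $H^1$. Summing (2) over $k$ shows that $A_0$ and $A_t$ are twins on $E$.

Finally, $\mathcal V(A_t)=\mathcal V(A_0)+c't$ with $c'\ne0$. Lemma 1 completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

Write $L_j=L_{A_j}$. Throughout, $\beta$ denotes a bounded Borel function. The first lemma adapts the moment argument of [GU, FGKU, FKU] to measurable coefficients.

**Lemma 5.** *Let $u_1,u_2\in H^s(\mathbb R^n)$ satisfy $u_1=u_2$ and $L_1^su_1=L_2^su_2$ in a nonempty open set $W\subset\Omega_e$. Then $\beta(L_1)u_1=\beta(L_2)u_2$ in $\Omega_e$ for every $\beta$.*

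*Proof.* Fix $\varphi\in C_c^\infty(W)$. Let $m$ be the complex measure on $[0,\infty)$ defined by
$$\int\beta\,dm=\big(\beta(L_1)u_1-\beta(L_2)u_2,\ \varphi\big).$$
We have $L_j^k\varphi=(-\Delta)^k\varphi\in C_c^\infty(W)$. So $|m|$ has moments of all orders, and the hypotheses give
$$\int\lambda^k\,dm=\int\lambda^{k+s}\,dm=0\qquad(k=0,1,\dots).\tag{10}$$

For some $\delta>0$ and all $|\tau|\le\delta$, the free wave $\cos(\tau\sqrt{-\Delta})\varphi$ is supported in $W$. It therefore equals $\cos(\tau\sqrt{L_j})\varphi$, and so $\int\cos(\tau\sqrt\lambda)\,dm=0$ for these $\tau$. The formula
$$e^{-t\lambda}=(4\pi t)^{-1/2}\int_{\mathbb R}e^{-\tau^2/4t}\cos(\tau\sqrt\lambda)\,d\tau$$
shows that $H(t)=\int e^{-t\lambda}\,dm$ satisfies $|H(t)|\le Ce^{-\delta^2/8t}$.

Next we use the absolutely convergent integral
$$\int_0^\infty\Big(e^{-t\lambda}-\sum_{l=0}^k\frac{(-t\lambda)^l}{l!}\Big)t^{-k-s-1}\,dt=\Gamma(-k-s)\lambda^{k+s}.$$
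By Fubini's theorem and (10), $\int_0^\infty H(t)t^{-k-s-1}dt=0$ for all $k\ge0$.

Thus all moments of the integrable, exponentially decaying function $\tau^{s-1}H(1/\tau)$ on $(0,\infty)$ vanish. Its Fourier transform is analytic near the real axis and vanishes to infinite order at $0$. Hence $H=0$.

It follows that $e^{-tL_1}u_1-e^{-tL_2}u_2$ vanishes in $W$ for $t>0$. It solves the ordinary heat equation in $\Omega_e$, so it is real analytic in $x$ there, and it vanishes on the connected set $\Omega_e$. For any $\varphi\in L^2(\Omega_e)$, the corresponding measure $m$ now has zero Laplace transform. Therefore $m=0$. ∎

**Step 1. Full exterior data.** By (1), Lemma 5 applies to $u_1^f,u_2^f$ for $f\in C_c^\infty(W_1)$. Take $\beta=\min(\lambda^s,k)$ and let $k\to\infty$. This shows that the two DN maps agree on all of $\Omega_e$ for these $f$.

By symmetry, they agree on $W_1$ for every $f\in C_c^\infty(\Omega_e)$. A second application of Lemma 5 gives
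$$\beta(L_1)u_1^f=\beta(L_2)u_2^f\ \text{ in }\Omega_e\qquad\text{for all }f\in C_c^\infty(\Omega_e)\text{ and all }\beta.\tag{11}$$

**Step 2. An isometry.** Let $\mathcal N_j$ be the closed span of the eigenfunctions of $L_j$, and let $\mathcal H_j=\mathcal N_j^\perp$. Zero is not an eigenvalue. An eigenfunction with positive eigenvalue vanishes in $\Omega_e$, by Rellich's lemma and analyticity. So every element of $\mathcal N_j$ vanishes in $\Omega_e$.

For a bounded measurable set $G$, the operator $1_G(L_j+1)^{-1}$ is compact. The RAGE theorem [ReS, Theorem XI.115] therefore gives
$$\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\|e^{-itL_j}v\|_{L^2(G)}^2\,dt=0,\qquad v\in\mathcal H_j.\tag{12}$$

Consider the closed subspace
$$\mathcal G=\{(v_1,v_2)\in\mathcal H_1\times\mathcal H_2:\ \beta(L_1)v_1=\beta(L_2)v_2\text{ in }\Omega_e\text{ for all }\beta\}.$$
It is invariant under $\beta(L_1)\oplus\beta(L_2)$. By (12), $\|v_j\|^2$ is the long-time average of $\|e^{-itL_j}v_j\|^2_{L^2(\Omega_e)}$. Hence $\|v_1\|=\|v_2\|$ on $\mathcal G$.

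So $\mathcal G$ is the graph of an isometry $U$. Its domain $\mathcal D\subset\mathcal H_1$ is closed and invariant under every $\beta(L_1)$. By (11), $\mathcal D$ contains the projection of each $u_1^f$ onto $\mathcal H_1$.

**Step 3. The isometry is unitary from $\mathcal H_1$ to $\mathcal H_2$.** Let $v\in\mathcal H_1\ominus\mathcal D$. Then $(v,u_1^f)=0$, so
$$|(v,f)|=|(v,u_1^f-f)|\le C\|v\|_{L^2(\Omega)}\|f\|_{H^s},\qquad f\in C_c^\infty(\Omega_e).$$
Let $G$ be an open ball containing $\overline\Omega$. Split an arbitrary test function by a cutoff in $C_c^\infty(G)$ that equals $1$ near $\overline\Omega$. This yields $\|v\|_{H^{-s}}\le C\|v\|_{L^2(G)}$, and hence
$$\|(1+L_1)^{-s/2}v\|\le C\|v\|_{L^2(G)}.$$

The same inequality holds for $e^{-itL_1}v$, which also lies in $\mathcal H_1\ominus\mathcal D$. Its left side does not depend on $t$, so (12) forces $v=0$. Thus $\mathcal D=\mathcal H_1$. By symmetry, the range of $U$ is $\mathcal H_2$.

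**Step 4. Cauchy data.** Extend $U$ by zero on $\mathcal N_1$. Then $U\beta(L_1)=\beta(L_2)U$, and
$$Uv=v\quad\text{and}\quad U^*v=v\quad\text{in }\Omega_e,\qquad\text{for every }v\in L^2(\mathbb R^n).$$
In particular, $U$ and $U^*$ map $H^1$ into $H^1$ and preserve traces on $\partial\Omega$.

Let $u\in H^1(\Omega)$ solve $-\operatorname{div}A_1\nabla u=\lambda u$, and extend it to $H^1(\mathbb R^n)$. For $\psi\in H^1(\mathbb R^n)$, the intertwining gives
$$\mathcal E_{A_2}(Uu,\psi)-\lambda(Uu,\psi)=\mathcal E_{A_1}(u,U^*\psi)-\lambda(u,U^*\psi).$$
The integrals over $\Omega_e$ cancel, leaving
$$\int_\Omega\big(A_2\nabla Uu\cdot\nabla\bar\psi-\lambda\,(Uu)\bar\psi\big)=\langle A_1\nabla u\cdot\nu,\ \bar\psi\rangle_{\partial\Omega}.$$
So $Uu$ solves the equation for $A_2$ in $\Omega$ and has the same Cauchy data as $u$. Exchanging the indices finishes the proof. ∎

## 6. Proof of Theorem C

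We use three published results.

- **Lipschitz uniqueness** [CR]. For $n\ge3$, positive Lipschitz scalar conductivities on the closure of a bounded Lipschitz domain are determined by $\mathcal C(0)$.
- **Planar uniqueness** [ALP, Theorem 1]. On a bounded simply connected planar domain, two conductivities with the same $\mathcal C(0)$ satisfy $A_2=\Phi_*A_1$ for a $W^{1,2}$ homeomorphism $\Phi$ fixing the boundary. By uniform ellipticity, $\Phi$ is quasiconformal.
- **Unique continuation.** A solution of $-\operatorname{div}A\nabla u=\lambda u$ in a connected open set that vanishes on a nonempty open subset is zero, provided $A$ is Lipschitz [H, Theorem 17.2.6] or $n=2$ [A].

In both cases of Theorem C, the operators $L_j$ have no eigenvalues. Indeed, an eigenfunction vanishes in $\Omega_e$, and unique continuation applies. In case (b) we first replace $\sigma_j$ on $\Omega_e$ by a positive Lipschitz extension of $\sigma_j|_\Omega$; the eigenfunction still solves the equation.

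**Lemma 6.** *If (1) holds, $A_1=A_2=A$, and $L=L_A$ has no eigenvalues, then $q_1=q_2$.*

*Proof.* By (12), a function $v\in L^2$ with $e^{-itL}v=0$ in $\Omega_e$ for all $t$ is zero. So (11) gives $u_1^f=u_2^f=:u^f$. Subtracting the two equations, we get $(q_1-q_2)u^f=0$ in $\Omega$ for all $f\in C_c^\infty(\Omega_e)$.

Let $\psi\in\widetilde H^s(\Omega)$ solve $(L^s+q_1)\psi=q_1-q_2$ in $\Omega$. Then
$$\mathcal B_{A,q_1}(\psi,f)=-\mathcal B_{A,q_1}(\psi,u^f-f)=-\int_\Omega(q_1-q_2)\overline{u^f}=0 .$$
Thus $\psi=L^s\psi=0$ in $\Omega_e$. Lemma 5 with $u_2=0$, followed by (12), gives $\psi=0$. Hence $q_1=q_2$. ∎

*Proof of (b).* Theorem B and [CR] give $\sigma_1=\sigma_2$. Lemma 6 then gives $q_1=q_2$. ∎

*Proof of (a).* The domain $\Omega$ is simply connected, because it is Lipschitz and its exterior is connected. By Theorem B and [ALP], $A_2=\Phi_*A_1$ for a quasiconformal map $\Phi$, which we extend by the identity to $\mathbb R^2$. We use a second frequency to show that $\Phi$ preserves area.

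Let $w_j$ solve $\operatorname{div}A_j\nabla w_j=w_j$ in $\Omega$ with boundary value $1$. The maximum principle, continuity up to the boundary and Harnack's inequality give $0<c\le w_j\le1$.

For real $v\in H^1\cap L^\infty(\Omega)$ and $u=w_jv$, the algebraic identity (7) gives
$$\int_\Omega w_j^2A_j\nabla v\cdot\nabla v=\int_\Omega\big(A_j\nabla u\cdot\nabla u+u^2\big)-\langle A_j\nabla w_j\cdot\nu,\ v^2\rangle_{\partial\Omega}.$$
Minimize over $v$ with a given bounded trace; by truncation, bounded competitors suffice. The minimum of the right side is determined by $\mathcal C_{A_j}(-1)$, which does not depend on $j$. Bounded traces are dense in $H^{1/2}(\partial\Omega)$, so $w_1^2A_1$ and $w_2^2A_2$ have the same Cauchy data at $\lambda=0$.

By [ALP] again, $w_2^2A_2=\Psi_*(w_1^2A_1)$ for a quasiconformal map $\Psi$, which we also extend by the identity.

The map $\Psi^{-1}\circ\Phi$ preserves the measurable conformal structure defined by $A_1$. In isothermal coordinates, provided by the measurable Riemann mapping theorem, it is a conformal automorphism of $\mathbb C$. It fixes an open set, so it is the identity. Hence $\Psi=\Phi$ and $w_2\circ\Phi=w_1$.

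For $\varphi\in C_c^\infty(\Omega)$ we now have
$$\int w_2\varphi=-\int A_2\nabla w_2\cdot\nabla\varphi=-\int A_1\nabla w_1\cdot\nabla(\varphi\circ\Phi)=\int(w_2\varphi)\circ\Phi .$$
Since $w_2>0$, the map $\Phi$ preserves area. A quasiconformal map of the plane with Jacobian $1$ has bounded derivative, and so does its inverse. Thus $\Phi$ is bi-Lipschitz.

By gauge invariance, the pairs $(A_2,q_1\circ\Phi^{-1})$ and $(A_2,q_2)$ satisfy (1). Lemma 6 gives $q_2=q_1\circ\Phi^{-1}$. If both conductivities are scalar, then $\Phi$ is conformal and fixes $\Omega_e$, so it is the identity. ∎
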